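\documentclass{amsart}
\usepackage{amssymb,latexsym}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}

\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Sym}{Sym}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\Oo}{\mathcal{O}}
\newcommand{\Ii}{\mathcal{I}}
\newcommand{\Ff}{\mathcal{F}}
\newcommand{\Qq}{\mathcal{Q}}
\newcommand{\Bb}{\mathcal{B}}
\newcommand{\Ww}{\mathcal{W}}

\begin{document}

\title[Rational curves on a general Calabi--Yau hypersurface]
{Rational curves of almost exponential degree \\ on a general Calabi--Yau hypersurface}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We establish the higher-dimensional form of Clemens' conjecture in an almost exponential range of degrees:
\emph{for $n$ large and $e\le \exp(n/(\log n)^3)$, the rational curves of degree $e$ on a general hypersurface of degree $n+1$ in $\PP^n$ are smooth and unobstructed, and form an irreducible family of the expected dimension $n-4$.}
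\end{abstract}

\maketitle

\section{Introduction}

On a very general hypersurface of degree $n+1$ in $\PP^n$, $n\ge 4$, the rational curves of each degree are expected to form a family of dimension $n-4$. For $n=4$ this is Clemens' conjecture \cite{c}; for arbitrary $n$ see \cite{k2}, \cite{v1} and \cite[Conjecture 3.1]{ry}. Our result is the following, where a rational curve is an integral curve of geometric genus $0$.

\begin{theorem}\label{main}
There is an integer $n_0$ with the following property. Let $n\ge n_0$, set $E:=\exp(n/(\log n)^3)$, and let $X\subset\PP^n$ be a general hypersurface of degree $n+1$. Then for all positive integers $e,e'\le E$:

\quad (a) every rational curve $C\subset X$ of degree $e$ is smooth, and $h^1(N_{C,X})=h^1(\Ii_C(n+1))=0$;

\quad (b) these curves form a non-empty, smooth and irreducible variety $R_e(X)$ of dimension $n-4$, whose general member has normal bundle $\Oo^{\oplus (n-4)}\oplus\Oo(-1)^{\oplus 2}$;

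\quad (c) the pairs of distinct curves which meet form a subset of dimension at most $n-5$ of $R_e(X)\times R_{e'}(X)$.
\end{theorem}

For the quintic threefold, finiteness is proved in \cite{k} for $e\le 7$, in \cite{jk} for $e\le 9$, in \cite{c1,c2} for $e=10,11$, and in \cite{bf} for smooth curves of degree $12$. In arbitrary dimension the best range known to us is the linear one $e\le n+3$, which comes from the regularity theorem of \cite{glp} (see \cite{f} and \cite[\S 3]{ry}). Statements in all degrees are announced in the preprint \cite{w}; the later literature treats the problem as open, and we do not use them.

Clemens' conjecture matters both for the meaning of the numbers predicted by mirror symmetry \cite{gmp,g} and because it conflicts with a conjecture of Lang \cite{v2}. Theorem \ref{main} has a consequence in each direction.

\begin{corollary}\label{gw}
In the setting of Theorem \ref{main}, let $\nu_e$ be the number of rational curves of degree $e$ on $X$ which meet a general $3$-plane, and let $H$ be the hyperplane class. For $e\le E$ the genus $0$ Gromov--Witten invariants of $X$ satisfy
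$$\langle H^{n-3}\rangle_{e}=\sum_{k\mid e}k^{-2}\nu_{e/k}.$$
Thus the instanton numbers of degree at most $E$ count smooth rational curves.
\end{corollary}

\begin{corollary}\label{lang}
For $n\ge n_0$, a very general $X$ is not covered by curves of geometric genus $1$ and degree at most $E$.
\end{corollary}

We use the incidence method of \cite{k,jk,bf}. Put $d:=n+1$ and let $S=\bigoplus S_t$ be the coordinate ring of $\PP^n$. Let $M_e\subset H^0(\Oo_{\PP^1}(e))^{d}$ be the open set of tuples without common zero which map $\PP^1$ birationally onto a curve. Let $M_{e,e'}\subset M_e\times M_{e'}$ be the open set of pairs of embeddings with distinct images. Below, $M$ is any of these finitely many spaces with $e,e'\le E$. A point $f\in M$ is thus a $d$-tuple of sections of a line bundle $L$, of total degree $\varepsilon$, on a disjoint union $\widetilde C$ of $r\le 2$ copies of $\PP^1$. We write $C$ for its image, $I=\bigoplus I_t$ for the ideal of $C$, and
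$$A_t:=S_t/I_t\subseteq H^0(L^t),\qquad h(t):=\dim A_t,\qquad j(t):=t\varepsilon+r-h(t).$$
Let $\delta$ be the length of $f_*\Oo_{\widetilde C}/\Oo_C$. If $\delta=0$, then $j(t)=h^1(\Ii_C(t))$.

Partition $M$ into finitely many smooth irreducible locally closed \emph{strata} $Z$ on which $h(1),\dots,h(d)$ and $\delta$ are constant. Each $\Ww_Z:=\{(f,F): f\in Z,\ F\in I_d\}$ is a vector bundle over $Z$. In the same way we get a vector bundle $\Ww^\circ$ over the open subset $M^\circ\subseteq M$ where $j(d)=0$. Throughout, $X=\{F=0\}$ is smooth and $F$ is a regular value of the projections of all these bundles to $S_d$. Hence $Z_F:=\{f\in Z: F(f)=0\}$ is either empty or of dimension
\begin{equation}\label{dim}
\dim Z_F=\dim Z-h(d)=rn+j(d)-\codim Z .
\end{equation}
The problem is to bound $j(d)$ in terms of $\codim Z$.

Our approach is to pass from the Calabi--Yau degree $d$ to a Fano degree $t$, where the theorem of Riedl and Yang \cite{ry} is available for curves of every degree. It implies that $\codim Z$ is at least a large multiple of $j(t)$ (Lemma \ref{fano}). This suffices when $j(d)\le j(t)$, which holds if $h$ already grows linearly in degree $t$ (Section \ref{lin}). Otherwise $h$ grows at least quadratically, as it does for curves of high degree on a surface of low degree. Such strata can be too large for any dimension count. We show by an infinitesimal argument that they contribute no curve to a general $X$ (Section \ref{quad}).

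We do not obtain the conjecture in all degrees. The constant $n_0$ is effective but very large, so nothing new is proved for the quintic. On the other hand, the vanishing of $h^1(\Ii_C(d))$ for $C\subset X$ forces $de+1<\binom{2n+1}{n}\le 4^n$; for $n=4$ this is the limit $e\le 24$ of \cite{jk2}. So in Theorem \ref{main} the size of $\log E$ is optimal up to a factor $O((\log n)^3)$.

The ground field is $\CC$.

\section{Linear case}\label{lin}

Let $D$ be the power of $2$ with $d/1000<D\le d/500$. Let $\ell$ be the least integer such that
\begin{equation}\label{ell}
(4/3)^{\ell-18}>2\log_2 d,
\end{equation}
and set $m_l:=2^{-l}D-1$ for $0\le l\le \ell$ and $\mu:=m_\ell$. Note that $m_{l}=2m_{l+1}+1$. Since $\log 2/\log(4/3)<5/2$, we have $2^\ell=O((\log n)^{5/2})$. We choose $n_0$ so that $\mu\ge 10$ and $E\le 2^\mu$ for all $n\ge n_0$. Then for every $f\in M$ and all integers $t,\kappa$ with $\mu\le t\le d/8$ and $\kappa\ge d/4$,
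\begin{equation}\label{room}
\binom{t+\kappa}{t}\ge 3^t>2(tE+1)\ge h(t).
\end{equation}
Hence any $\kappa+1$ independent linear forms satisfy a non-zero relation of degree $t$ on $C$.

We need the following result \cite[Theorem 3.3]{ry}, which extends \cite{hrs}. If $Y\subset\PP^N$ is a general hypersurface of degree $t\le N-2$, then $\overline{M}_{0,0}(Y,a)$ has dimension $a(N+1-t)+N-4$ for all $a\ge 1$.

\begin{lemma}\label{cone}
Let $G_0$ be a general form of degree $t$ in $s:=t+3$ variables. Then the cone $\{z\in H^0(\Oo_{\PP^1}(e))^s: G_0(z)=0\}$ has codimension at least $te+1$.
\end{lemma}

\begin{proof}
Write a non-zero solution as $z=gz'$, where $z'$ has degree $a\le e$ and no common zero. The tuples $z'$ depend on at most $a(s-t)+s-1$ parameters. This is clear for $a=0$, and for $a\ge1$ it follows from the theorem just quoted. The factor $g$ adds $e-a$ parameters. The total is at most $e(s-t)+s-1=s(e+1)-(te+1)$.
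\end{proof}

\begin{lemma}\label{fano}
Let $t,c$ be positive integers with $\mu\le t\le d/8$ and $c(t+3)\le 3d/4$. Then every stratum $Z\subseteq M$ satisfies $\codim Z\ge c\, j(t)$.
\end{lemma}

\begin{proof}
Set $s:=t+3$ and $\kappa:=d-cs\ge d/4$, and fix $f\in Z$. We claim that
\begin{equation}\label{restr}
I_t+\Lambda S_{t-1}=S_t
\end{equation}
for a general $\kappa$-dimensional subspace $\Lambda\subset S_1$. Let $\Lambda'\subseteq S_1$ be any subspace of dimension $\kappa+1$. By (\ref{room}) there is a non-zero $G\in I_t\cap\Sym^t\Lambda'$. For a general hyperplane $\Lambda\subset\Lambda'$, the form $G$ is congruent modulo $\Lambda$ to a non-zero multiple of $z^t$, where $z$ spans $\Lambda'/\Lambda$. So $z^t\in I_t+\Lambda S_{t-1}$ for a general flag $\Lambda\subset\Lambda'$, that is, for general $\Lambda$ and general $z\in S_1/\Lambda$. These powers span $\Sym^t(S_1/\Lambda)$, which proves (\ref{restr}).

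Take coordinates consisting of a basis of $\Lambda$ and of $c$ blocks $z^{(1)},\dots,z^{(c)}$ of $s$ variables each. By (\ref{restr}) there are $G_1,\dots,G_c\in I_t$ with $G_i\equiv G_0(z^{(i)})$ modulo $\Lambda$. Consider the cone
$$\Sigma:=\{u\in H^0(L)^d: G_1(u)=\dots=G_c(u)=0\}.$$
Intersect it with the linear subspace on which the coordinates in $\Lambda$ vanish. The result is a product of $cr$ cones as in Lemma \ref{cone}, so it has codimension at least $c(t\varepsilon+r)$ in that subspace. Every component of $\Sigma$ contains $0$. Hence $\dim\Sigma\le\dim M-c(t\varepsilon+r)$.

The tuples $(u,G_1',\dots,G_c')\in Z\times S_t^{\,c}$ with $G'_i(u)=0$ for all $i$ form an irreducible variety of dimension $\dim Z+c(\dim S_t-h(t))$. Its fiber over $(G_1,\dots,G_c)$ is non-empty and lies in $\Sigma$. Therefore
$$\dim Z-c\,h(t)\le \dim\Sigma\le \dim M-c(t\varepsilon+r).\qedhere$$
\end{proof}

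We call a finite set \emph{independent in degree $t$} if it imposes independent conditions on $S_t$. It is then independent in all higher degrees.

\begin{lemma}\label{reg}
Let $f\in M$ have image $C\subset X$, let $\Gamma$ be a general hyperplane section of $C$, and let $\mu\le t\le d/8-3$.

\quad (a) If $j(d)\le j(t)$, then $j(t)\le 4(t+3)$ and $\Gamma$ is independent in degree $5t+12$.

\quad (b) If $\Gamma$ is independent in degree $t$, then $\Ii_C$ is $5(t+3)$-regular and $j(d)=\delta\le d/2$.
\end{lemma}

\begin{proof}
(a) Let $Z$ be the stratum of $f$, and set $s:=t+3$ and $c:=\lfloor 3d/(4s)\rfloor$. Since $s\le d/8$, we have $c-1\ge 3d/(4s)-2\ge d/(2s)$. Lemma \ref{fano} and (\ref{dim}) give
$$c\,j(t)\le\codim Z\le j(d)+rn\le j(t)+2d,$$
so $j(t)\le 4s$. The restriction $H^0(L^t)\to H^0(\Oo_\Gamma(t))$ is surjective, so $\Gamma$ imposes at least $\varepsilon-j(t)$ conditions on $S_t$. The Hilbert function of a finite set increases strictly until it reaches the cardinality. Hence $\Gamma$ is independent in degree $t+j(t)\le 5t+12$.

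(b) For $u>t$ we have $h(u)-h(u-1)\ge\varepsilon$, i.e. $j(u)\le j(u-1)$. Thus $j(d)\le j(t)$, and (a) gives $j(t)\le 4s\le d/2$. The ideal sheaf of $\Gamma$ in its hyperplane is $(t+1)$-regular. By Mumford's argument \cite[Lecture 14]{m}, $h^2(\Ii_C(u))=0$ for $u\ge t-1$, and from $u=t$ on the number $h^1(\Ii_C(u))$ decreases strictly until it is $0$. As $h^1(\Ii_C(t))\le j(t)\le 4s$, the sheaf $\Ii_C$ is $5s$-regular. Finally $5s\le d$, so $h(d)=\chi(\Oo_C(d))=d\varepsilon+r-\delta$.
\end{proof}

\begin{lemma}\label{sing}
For $i=1,2$, the locus $\{\delta\ge i\}$ has codimension at least $i(n-2)$ in $M$.
\end{lemma}

\begin{proof}
If $\delta\ge1$, then $f$ maps some subscheme $\xi\subset\widetilde C$ of length $2$ to a point. The restrictions to $\xi$ of the $d$ coordinates of $f$ lie on a line of $H^0(L_{|\xi})$. So the coordinates lie in a hyperplane $B\subset H^0(L)$ which depends on $3$ parameters, two for $\xi$ and one for the line. This gives codimension at least $d-3=n-2$.

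Let $C'$ be obtained from $\widetilde C$ by contracting $\xi$ to a node or an ordinary cusp. Then $f$ factors through $f':C'\to C$, and $B=H^0(C',f'^*\Oo(1))$. If $r=1$, then $C'$ has arithmetic genus $1$, and $e\ge3$ because $C$ is singular. If $r=2$, then $C'$ consists of two smooth rational curves meeting at one point. In both cases $f'^*\Oo(1)$ is very ample, and the subschemes of length $2$ of $C'$ form a $2$-dimensional family. If $\delta\ge2$, then $f'$ is not an embedding, and we repeat the argument. The coordinates of $f$ then lie in a subspace of codimension $2$ depending on $6$ parameters, which gives codimension at least $2d-6$.
\end{proof}

The next lemma is Castelnuovo's classical estimate.

\begin{lemma}\label{cast}
For $f\in M_e$ and $t\ge m\ge1$ we have
$$h(t)-h(t-m)\ge\min\{me,\ \lfloor t/m\rfloor(h(m)-2)+1\}.$$
\end{lemma}

\begin{proof}
The linear system $A_m$ maps $\PP^1$ birationally onto a non-degenerate curve of degree $me$ in $\PP^{h(m)-1}$. The $me$ zeros of a general $G\in A_m$ give points in linearly general position in $\PP^{h(m)-2}$. So they impose at least $\min\{me,\ i(h(m)-2)+1\}$ conditions on $A_{im}$ \cite[Chapter III]{acgh}, and hence on $A_t$ if $t\ge im$. The subspace $GA_{t-m}\subseteq A_t$ vanishes at these points.
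\end{proof}

We say that $f\in M_e$ is \emph{of linear type} if
\begin{equation}\label{type}
2^l(h(m_l)-2)+1\ge m_le\quad\text{for some } l \text{ with } 1\le l\le\ell,
\end{equation}
and \emph{of quadratic type} otherwise. Lemma \ref{noquad}, whose proof uses only Lemma \ref{cast} and (\ref{room}) from this section, shows that every rational curve of degree at most $E$ on $X$ is of linear type. Granting this, we prove Theorem \ref{main}.

\begin{proof}[Proof of Theorem \ref{main}]
\emph{Part (a).} Let $f\in M_e$ have image $C\subset X$, and take $l$ as in (\ref{type}). Lemma \ref{cast} gives $j(u)\le j(u-m_l)$ for all $u\ge D$. Starting from $d$ and subtracting $m_l<D/2$ repeatedly, we reach an integer $t$ with $D/2\le t<D$ and $j(d)\le j(t)$. By Lemma \ref{reg}(a), a general hyperplane section of $C$ is independent in degree $6D-3$. By Lemma \ref{reg}(b), $\Ii_C$ is $30D$-regular and $j(d)=\delta\le d/2$.

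On any stratum with $0<j(d)=\delta\le d/2$, Lemma \ref{sing} gives $\codim Z\ge\delta+n-3$. By (\ref{dim}), such a stratum satisfies
\begin{equation}\label{small}
\dim Z_F\le rn-(n-3).
\end{equation}
So the points $f\in M_e$ with $F(f)=0$ and $\delta>0$ form a set of dimension at most $3$. The group $GL_2$ acts on this set with finite stabilizers, hence it is empty. Thus $C$ is smooth and $h^1(\Ii_C(d))=j(d)=0$.

In particular $f\in M^\circ$. Since $F$ is a regular value of $\Ww^\circ\to S_d$, the differential of $F$ maps $H^0(L)^d$ onto $A_d=H^0(\Oo_C(d))$. The exact sequence
$$0\to N_{C,X}\to N_{C,\PP^n}\to\Oo_C(d)\to0$$
and $h^1(N_{C,\PP^n})=0$ give $h^1(N_{C,X})=0$. Hence the open subscheme $R_e(X)$ of the Hilbert scheme is smooth of dimension $\chi(N_{C,X})=n-4$ at each of its points.

\emph{Part (c).} Let $f\in M_{e,e'}$ have image $C_1\cup C_2\subset X$, and let $\Gamma_1\cup\Gamma_2$ be a general hyperplane section. As $\Ii_{C_1}$ is $30D$-regular, some form of degree $30D$ vanishes on $C_1$ and at no point of $\Gamma_2$. The same holds with the indices exchanged. Each $\Gamma_i$ is independent in degree $6D-3$, so $\Gamma_1\cup\Gamma_2$ is independent in degree $36D-3\le d/8-3$. Lemma \ref{reg}(b) gives
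\begin{equation}\label{pair}
j(d)=\delta\le d/2 .
\end{equation}
By (\ref{small}), the pairs with $\delta>0$ form a set of dimension at most $n+3$. Dividing by $GL_2\times GL_2$ leaves dimension at most $n-5$.

\emph{Part (b).} Let $f\in M_e$ be general. Its image $C$ is smooth by Lemma \ref{sing}, and $j(D)=0$ by Lemma \ref{fano}. So $\Ii_C$ is $(D+1)$-regular, and $A_t=H^0(L^t)$ for $t\ge D$. Set $N:=N_{C,\PP^n}$. A linear presentation of $\Ii_C(D+1)$ restricts to an exact sequence
$$(L^{-1})^{\oplus b}\to I_{D+1}\otimes\Oo_C\to N^\vee\otimes L^{D+1}\to0 .$$
After twisting by $L^{d-D-1}$, the kernel of the second map is globally generated, so its $H^1$ vanishes. Since $d-D-1\ge D$, it follows that $I_d\to \mathrm{Hom}(N,L^d)$ is surjective.

Set $\Bb:=\Oo^{\oplus(n-4)}\oplus\Oo(-1)^{\oplus2}$. The bundle $N$ has rank $n-1$ and degree $de-2$, and $\Bb^\vee\otimes N$ is globally generated. A general map $\Bb\to N$ drops rank in codimension $2$, hence nowhere, and its cokernel is $L^d$. So there is a hypersurface of degree $d$, smooth along $C$, in which $C$ has normal bundle $\Bb$. As $h^1(\Bb)=0$, the map $\Ww^\circ\to S_d$ is submersive at the corresponding point, hence dominant. Having normal bundle $\Bb$ is an open condition on the irreducible variety $\Ww^\circ$. Thus for general $X$ the variety $R_e(X)$ is non-empty, and a dense open set of its curves have normal bundle $\Bb$.

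It remains to prove irreducibility. By (c) and $n>4$, a general point of any component of $R_e(X)\times R_e(X)$ is a pair of disjoint curves. Such a pair has $j(d)=0$ by (\ref{pair}). The incidence variety over the open subset $\{j(d)=0\}$ of $M_{e,e}$ is irreducible. Hence $\Ww^\circ\times_{S_d}\Ww^\circ$ has only one component dominating $S_d$. This implies that the generic fiber of $\Ww^\circ\to S_d$ is geometrically irreducible, so $R_e(X)$ is irreducible for general $X$.
\end{proof}

\section{Quadratic case}\label{quad}

Fix $f\in M_e$ with image $C\subset X$. Let $Z$ be its stratum, and let $V\subseteq H^0(\Oo_{\PP^1}(e))^d$ be the tangent space to $Z$ at $f$. We dehomogenize and view binary forms as elements of $K:=\CC(\PP^1)$. For a form $G$ and $v\in K^d$, set $\partial G(v):=\sum_i v_i\,\frac{\partial G}{\partial x_i}(f)$. Define
$$T_m:=\{v\in K^d: \partial G(v)=0\text{ for all }G\in I_m\},$$
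$$k(m):=\dim_KT_m,\qquad p(m):=\dim_{\CC}V/(V\cap T_m).$$
Thus $k(m)$ is the dimension of the Zariski tangent space to the affine scheme defined by $I_m$ at a general point of the cone over $C$. The number $p(m)$ counts the parameters on which $I_m$ depends as $f$ moves in $Z$. We have $f\in T_m$, and $T_m\subseteq T_{m'}$ for $m'\le m$.

We shall bound $p(m)$ from below and from above. Fix $x,y\in A_1$ without common zero, and let $\Pi_a\subseteq A_a$ be the span of the monomials $x^iy^{a-i}$.

\begin{lemma}\label{tan}
We have $\partial G(V)\subseteq A_m$ for all $G\in I_m$ with $m\le d$. Moreover $\partial F(V)=A_d$.
\end{lemma}

\begin{proof}
The spaces $I_m$ form a vector bundle over $Z$. So, given $v\in V$ and $G\in I_m$, there is $G'\in S_m$ with $(G+\tau G')(f+\tau v)=0$ modulo $\tau^2$. This says that $\partial G(v)=-G'(f)\in A_m$. The tangent space to $\Ww_Z$ at $(f,F)$ is $\{(v,F')\in V\times S_d:\partial F(v)+F'(f)=0\}$. It surjects onto $S_d$ because $F$ is a regular value.
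\end{proof}

\begin{lemma}\label{rank}
(a) If $\mu\le m\le d/8$, then $k(m)\le\lceil d/4\rceil$.

\quad (b) For all $m\ge1$ we have $k(2m+1)\,h(m)\le h(2m+1)$.
\end{lemma}

\begin{proof}
(a) Set $\kappa:=\lceil d/4\rceil$ and suppose $k(m)>\kappa$. Then some $\kappa+1$ of the coordinates map $T_m$ onto $K^{\kappa+1}$. Let $G\ne0$ be a form of least degree in these coordinates which vanishes on $C$. By (\ref{room}) its degree is at most $m$, so $\partial G$ is zero on $T_m$. Hence all partial derivatives of $G$ vanish on $C$, contrary to minimality.

(b) Choose $h(m)$ points $q_i$ on the affine cone over $C$ and forms $P_i\in S_m$ such that $P_i(q_i)=1$ and $P_i(q_{i'})=0$ for $i'\ne i$. Let $\Theta_i$ be the Zariski tangent space at $q_i$ to the scheme defined by $I_{2m+1}$. By semicontinuity $\dim\Theta_i\ge k(2m+1)$. Taking differentials gives a linear map $A_{2m+1}\to\bigoplus_i\Theta_i^\vee$, and it is enough to show that it is surjective. For $z\in S_1$, the form $P_i^2z$ has zero differential at $q_{i'}$ if $i'\ne i$. Its differential at $q_i$ is $z+2z(q_i)\lambda_i$, where $\lambda_i\in S_1$ is the differential of $P_i$ at $q_i$. By Euler's formula $\lambda_i(q_i)=m$. So the endomorphism $z\mapsto z+2z(q_i)\lambda_i$ of $S_1$ has determinant $1+2m\neq 0$.
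\end{proof}

The lower bound adapts the argument of Clemens \cite{c3} and Ein \cite{e} to a subspace of $A_d$ of positive codimension.

\begin{lemma}\label{lower}
If $k:=k(m)\le d/2$, then $h(d-2k)\le(2k+1)\,p(m)$.
\end{lemma}

\begin{proof}
By Lemma \ref{tan}, $U:=\partial F(V\cap T_m)$ has codimension at most $p(m)$ in $A_d$. If the inequality fails, then there is a non-zero $P\in A_{d-2k}$ with $P\,\Pi_{2k}\subseteq U$. Choose $v_0,\dots,v_{2k}\in V\cap T_m$ with $\partial F(v_i)=Px^iy^{2k-i}$. They generate a subsheaf $\Ff\subseteq\Oo(e)^{\oplus d}$ of some rank $\rho\le k$, and $\deg\Ff\le\rho e$.

The composition $\Oo^{\oplus(2k+1)}\to\Ff\to\Oo(de)$, where the second map is $\partial F$, has image isomorphic to $\Oo(2ke)$ and kernel $\Oo(-e)^{\oplus 2k}$. So the kernel of $\Ff\to\Oo(de)$ is a quotient of $\Oo(-e)^{\oplus2k}$ of rank $\rho-1$, and its degree is at least $-(\rho-1)e$. We get $2ke-(\rho-1)e\le\deg\Ff\le\rho e$, i.e. $2k+1\le2\rho$. This contradicts $\rho\le k$.
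\end{proof}

Lemma \ref{tan} gives at once $p(m)\le d\cdot h(m)$, but the factor $d$ is too large for our purpose. The next lemma reduces it by using the splitting of vector bundles on $\PP^1$.

\begin{lemma}\label{upper}
For $m\le d$ and $a\ge1$ we have $p(m)\le\bigl(k(m)+2d/a\bigr)\,h(m+a)$.
\end{lemma}

\begin{proof}
Set $k:=k(m)$. Let $T'\subseteq T_m$ be the $K$-span of $(\Pi_aV)\cap T_m$, where $\Pi_aV$ denotes the $\CC$-span of the products. Let $\mathcal T'\subseteq\Oo(e)^{\oplus d}$ be the subbundle with generic fiber $T'$. Since $\mathcal T'(ae)$ is generically generated by global sections, $\deg\mathcal T'\ge-kae$. Hence
$$\Qq:=\Oo(e)^{\oplus d}/\mathcal T'\cong\bigoplus_i\Oo(\alpha_i),\qquad \alpha_i\ge e,\qquad\sum_i\alpha_i\le(d+ka)e .$$
If $v\in V\cap T_m$, then $x^av\in T'$. Thus $V\cap T_m=V\cap T'$, and the image $Y\subseteq H^0(\Qq)$ of $V$ has dimension $p(m)$.

For $b\ge1$ let $\Qq_b$ be the sum of the summands with $\alpha_i\ge be$, and let $c_b$ be its rank. Then
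\begin{equation}\label{sum}
c_1\le d,\qquad\sum_{b\ge1}c_b=\sum_i\lfloor\alpha_i/e\rfloor\le d+ka .
\end{equation}
Set $Y_b:=Y\cap H^0(\Qq_b)$, so that $Y_1=Y$. Let $K_0:=\CC(x/y)\subseteq K$, and let $\rho_b$ be the dimension over $K_0$ of the $K_0$-span of $Y_b$ in $K^d/T'$.

We first show that
\begin{equation}\label{first}
(a+1)\rho_b\le\dim_\CC\Pi_aY_b\le c_b\,h(m+a).
\end{equation}
For the left inequality, multiply $\rho_b$ elements of $Y_b$ which are independent over $K_0$ by the $a+1$ monomials of $\Pi_a$. For the right one, note that $\Pi_aY_b$ injects into $K^d/T_m$, because $(\Pi_aV)\cap T_m\subseteq T'$. Its image spans a $K$-subspace of dimension at most $c_b$. So there are $G_1,\dots,G_{c_b}\in I_m$ such that $(\partial G_1,\dots,\partial G_{c_b})$ is injective on $\Pi_aY_b$. By Lemma \ref{tan} this map takes values in $A_{m+a}^{\oplus c_b}$.

Next we show that
\begin{equation}\label{second}
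\dim_\CC Y_b/Y_{b+1}\le(b+1)(\rho_b-\rho_{b+1}).
\end{equation}
Let $\pi:=(x:y):\PP^1\to\PP^1$, so that $\pi^*\Oo(1)=\Oo(e)$, and set $\mathcal G:=\pi_*(\Qq_b/\Qq_{b+1})$. The summands of $\Qq_b/\Qq_{b+1}$ have degree less than $(b+1)e$, so $H^0(\mathcal G(-b-1))=0$. The subspace $Y_b/Y_{b+1}\subseteq H^0(\mathcal G)$ generates a subsheaf of $\mathcal G$ of rank at most $\rho_b-\rho_{b+1}$. Each summand of this subsheaf has degree at most $b$, which gives (\ref{second}).

Summing (\ref{second}) over $b$ and using (\ref{first}) and (\ref{sum}), we obtain
$$p(m)\le\rho_1+\sum_{b\ge1}\rho_b\le\frac{2d+ka}{a+1}\,h(m+a).\qedhere$$
\end{proof}

By Lemmas \ref{lower} and \ref{upper}, fast growth of $h$ above a given degree makes $k$ large in that degree. By Lemma \ref{rank}(b), this forces fast growth of $h$ below that degree. We conclude by iterating.

\begin{lemma}\label{noquad}
No rational curve of degree at most $E$ on $X$ is of quadratic type.
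\end{lemma}

\begin{proof}
Suppose that $f$ is of quadratic type, and set $g_l:=h(D)/h(m_l)$ for $1\le l\le\ell$. Since (\ref{type}) fails, Lemma \ref{cast} gives $h(im_l)-h((i-1)m_l)\ge i(h(m_l)-2)$ for $1\le i\le2^l$. We sum over $i$ and use $2^lm_l\le D$ and $h(m_l)\ge4$ to get
\begin{equation}\label{growth}
g_l\ge4^{l-1}.
\end{equation}

Let $1\le l\le\ell-1$. Set $m:=m_{l+1}$, $k:=k(m)$ and $a:=m+1=2^{-l-1}D$, so that $m+a=m_l$. By Lemma \ref{rank}(a) we have $d-2k\ge D$. By (\ref{growth}) and $d<1000D$ we have $2d/a<4000\cdot2^l\le8000\sqrt{g_l}$. Lemmas \ref{lower} and \ref{upper} now give
$$g_l\le\frac{h(d-2k)}{h(m_l)}\le(2k+1)\Bigl(k+\frac{2d}a\Bigr)\le3k\bigl(k+8000\sqrt{g_l}\bigr).$$
This is impossible if $k\le2^{-15}\sqrt{g_l}$. Setting $\gamma_l:=\log_2g_l-30$, we conclude that
\begin{equation}\label{big}
k(m_{l+1})>2^{\gamma_l/2}\qquad(1\le l\le\ell-1).
\end{equation}

For $l\le\ell-2$, Lemma \ref{rank}(b) gives $k(m_{l+1})\le h(m_{l+1})/h(m_{l+2})=g_{l+2}/g_{l+1}$. With (\ref{big}) this yields
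$$\gamma_{l+2}\ge\gamma_{l+1}+\gamma_l/2 .$$
By (\ref{growth}), $\gamma_{17}\ge2$ and $\gamma_{18}\ge4$. Since $(4/3)^2<4/3+1/2$, induction gives $\gamma_l\ge(4/3)^{l-17}$ for $17\le l\le\ell$. Taking $l=\ell-1$ in (\ref{big}), we get
$$(4/3)^{\ell-18}\le\gamma_{\ell-1}<2\log_2k(m_\ell)\le2\log_2d,$$
which contradicts (\ref{ell}).
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Consequences}

\begin{proof}[Proof of Corollary \ref{gw}]
Call a rational curve of degree at most $e$ on $X$ \emph{good} if it has normal bundle $\Oo^{\oplus(n-4)}\oplus\Oo(-1)^{\oplus2}$ and meets no other rational curve of degree at most $e$. By Theorem \ref{main}, the curves which are not good sweep out a set of dimension at most $n-4$. A general $3$-plane $\Lambda$ misses its closure. By Kleiman's transversality theorem and a dimension count, for each $a\le e$ the universal curve over $R_a(X)$ meets $\Lambda$ transversally in $\nu_a$ points, lying on distinct curves.

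So near $\mathrm{ev}^{-1}(\Lambda)\subset\overline M_{0,1}(X,e)$ every stable map is a cover $\varphi$, of some degree $k\mid e$, of a good curve $C$. We have $h^0(\varphi^*N_{C,X})=n-4$. Hence the moduli stack is smooth there, and it is fibered over an open subset of $R_{e/k}(X)$ with fibers $\overline M_{0,1}(C,k)$. Its obstruction bundle has fibers $H^1(\varphi^*\Oo_{\PP^1}(-1))^{\oplus2}$. The Euler class of this bundle has degree $k^{-3}$ on $\overline M_{0,0}(\PP^1,k)$, by the Aspinwall--Morrison formula \cite[\S 9.2]{ck}. By the divisor equation, each of the $\nu_{e/k}$ points contributes $k\cdot k^{-3}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{lang}]
We follow Voisin's argument in \cite{v2}, keeping track of degrees. Suppose that such a covering family exists. Then there are smooth projective varieties $Y$ and $B$, a morphism $Y\to B$ whose general fiber has genus $1$, and a generically finite surjection $\varphi:Y\to X$ under which these fibers have degree at most $E$. By \cite[Lemma 1]{v2}, a very general $X$ is not swept out by elliptic curves of fixed modulus. After blowing up, the modulus therefore defines a non-constant morphism $Y\to\PP^1$, with fibers $Y_u$.

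The divisor $\varphi_*Y_\infty$ is linearly equivalent to $\varphi_*Y_u$ for general $u$, so it is non-zero. Each of its points lies on the image of a limit of stable maps of genus $1$ whose modulus tends to $\infty$. All components of such a limit are rational. So a divisor of $X$ is covered by rational curves of degree at most $E$. But by Theorem \ref{main} these curves sweep out a set of dimension at most $n-3=\dim X-2$.
\end{proof}

\end{document}
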